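# The classification of finite-volume conformal metrics of constant positive $Q$-curvature on $\mathbb R^3$ and $\mathbb R^4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all solutions of $(-\Delta)^{n/2}u=(n-1)!\,e^{nu}$ in $\mathbb R^n$ with $V=\int e^{nu}<\infty$, for $n=3$ and $n=4$. A non-spherical solution is known to behave like $-x\cdot Bx$ at infinity, for a nonzero matrix $B\ge0$. We prove that a solution with data $(B,V)$ exists if and only if $\frac1n\dim\ker B<V/|S^n|<1$, and that it is unique up to translation and nondegenerate. The same holds in every dimension $n\ge5$ for solutions of quadratic growth, whereas uniqueness fails for quartic growth. The proof shows that $e^{nu}$ is a mixture of Gaussians whose variances satisfy the FKG inequality. This yields an invariant cone for the linearized equation, which has no pointwise maximum principle.

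## 1. Introduction

A metric $e^{2u}|dx|^2$ on $\mathbb R^n$ has finite volume and the $Q$-curvature of the unit sphere exactly when
$$(-\Delta)^{n/2}u=(n-1)!\,e^{nu}\quad\text{in }\mathbb R^n,\qquad V:=\int_{\mathbb R^n}e^{nu}\,dx<\infty. \tag{1}$$
We consider smooth solutions. For odd $n$ the operator is $(-\Delta)^{1/2}\circ(-\Delta)^{(n-1)/2}$, understood as in [JMMX, H1]. The functions $\log\frac{2\lambda}{1+\lambda^2|x-x_0|^2}$ are the *spherical* solutions. For $n=2$ there are no others, by Chen and Li [CL].

### Previous results

For $n\ge3$ the basic structure theorem is due to Lin [L] for $n=4$, Martinazzi [M] for even $n$, Jin, Maalaoui, Martinazzi and Xiong [JMMX] for $n=3$, and Hyder [H1] for odd $n$.

**Theorem A.** *Every solution of (1) has the form $u=v-P$, where $P$ is a polynomial of degree at most $n-1$ that is bounded below, and*
$$v(x)=\frac{2}{|S^n|}\int\log\frac{1+|y|}{|x-y|}\,e^{nu(y)}dy=-\frac{2V}{|S^n|}\log|x|+o(\log|x|)\quad\text{as }|x|\to\infty. \tag{2}$$
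*The solution is spherical if and only if $P$ is constant.*

For $n=3,4$, non-spherical solutions have $V<|S^n|$ [L, JMMX]. Every such volume occurs, by Chang and Chen [CC] and by [JMMX]. Wei and Ye [WY] proved for $n=4$ that one can prescribe both $V<|S^n|$ and a positive definite quadratic form $P$. This was extended to all even dimensions by Hyder and Martinazzi [HM] and to odd dimensions by Hyder [H2].

Two questions separate these results from a classification.

1. Which pairs $(P,V)$ occur? Hyder and Martinazzi [HM, §1] asked whether, for $V<|S^n|$, the obvious integrability condition is sufficient.
2. How many solutions have given data $(P,V)$?

To my knowledge, no uniqueness or nondegeneracy theorem was available for the non-radial solutions in any dimension. The closest results concern functions of one variable. They include the Liouville equation on the line with Gaussian curvature function [AL], radial solutions with constant $P$ and a conical singularity [LLWY], and radial steady states of Keller–Segel type models [CCH].

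### New results

We answer both questions completely for $n=3,4$. Call $(B,V)$ *admissible* if $B$ is a nonzero positive semidefinite symmetric $n\times n$ matrix and
$$\frac{\dim\ker B}{n}<\frac{V}{|S^n|}<1. \tag{3}$$

**Theorem 1.** *Let $n\in\{3,4\}$.*

*(a) For each admissible $(B,V)$ there is exactly one solution $u=u_{B,V}$ of (1) with volume $V$ such that $u(-x)=u(x)$ and $u(x)=-x\cdot Bx+o(|x|^2)$. It satisfies*
$$u_{B,V}(x)=-x\cdot Bx-\frac{2V}{|S^n|}\log|x|+\mathrm{const}+o(1)\quad\text{as }|x|\to\infty.$$

*(b) Every non-spherical solution of (1) equals $u_{B,V}(\cdot-x_0)$ for exactly one admissible $(B,V)$ and one $x_0\in\mathbb R^n$.*

*(c) For $u=u_{B,V}$, the bounded distributional solutions of $(-\Delta)^{n/2}\phi=n!\,e^{nu}\phi$ are exactly the functions $e\cdot\nabla u$ with $e\in\ker B$.*

*For $n\ge5$ the same statements hold, with (b) restricted to solutions satisfying $u=o(|x|^4)$.*

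For example, a solution in $\mathbb R^3$ with $u=-x_1^2+o(|x|^2)$ exists if and only if $\frac43\pi^2<V<2\pi^2$. For quadratic $P$, the integrability condition of [HM] reads $V/|S^n|>\frac{1}{2n}\dim\ker B$. It is therefore not sufficient: the true threshold is twice as large.

**Corollary 2.** *Let $n\in\{3,4\}$. The metrics defined by non-spherical solutions of (1) are classified up to isometry by $V$ and by the eigenvalues of $B$, taken up to a common positive factor. The isometry group of $e^{2u_{B,V}}|dx|^2$ is $\{O\in O(n):O^TBO=B\}$.*

The growth restriction in higher dimensions is sharp.

**Theorem 3.** *Let $n\ge5$ and $\frac{n-1}{n}|S^n|<V<|S^n|$. For all large $b$, problem (1) has both a radial and a non-radial solution with volume $V$ and $P=b(|x|^2-1)^2+\mathrm{const}$. The two metrics are not isometric.*

### Method

Moving planes show that $\rho=e^{nu}/V$ is even in each of $n$ suitable coordinates. Perturbations that are odd in some coordinate are controlled by a maximum principle. The difficulty lies with the perturbations that are even in all coordinates. They depend on $n$ variables, and the volume constraint forces them to change sign. We proceed in three steps.

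1. The density $\rho$ is a mixture of centred Gaussians, and the mixing measure has positive correlations (Section 3).
2. Consequently the linearized operator preserves the cone generated by the differences "narrow Gaussian minus wide Gaussian". Testing against the generator of dilations shows that every solution is strictly stable under even perturbations (Section 4).
3. Every solution is then an attracting fixed point of an iteration that decreases the free energy. Connectedness leaves exactly one fixed point (Section 5).

Several ingredients have precedents. Gaussian representations of radial solutions are used for other equations in [CW, CZZ]. The FKG inequality for the mixing variables of a Gaussian mixture is used for random surfaces in [Bu, Se]. The cone argument is of Krein–Rutman type, and the iteration is the concave–convex procedure of [YR].

### Results used without proof

Besides Theorem A and textbook facts, we use the following. We write $\mathbb R^n_+=(0,\infty)^n$, and order and monotonicity are always coordinatewise.

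**(F1)** (Bernstein–Bochner [Bo, Ch. 4].) If $f$ is smooth on $\mathbb R^n_+$ and $(-\partial)^\alpha f\ge0$ for all multi-indices $\alpha$, then $f(t)=\int e^{-q\cdot t}dM(q)$ for a positive measure $M$ on $[0,\infty)^n$.

**(F2)** A probability measure is *associated* if any two bounded nondecreasing Borel functions have nonnegative covariance. Association is preserved by weak limits and by monotone maps [EPW]. A probability $p$ on $\{0,\dots,N\}^J$ with $p(k\vee l)p(k\wedge l)\ge p(k)p(l)$ for all $k,l$ is associated [FKG].

**(F3)** (Strassen; see [KKO, Thm. 1].) Let $\nu_1,\nu_2$ be finite measures of equal mass on $\mathbb R^n_+$, with $\int f\,d\nu_1\le\int f\,d\nu_2$ for all bounded nondecreasing Borel $f$. Then they are the marginals of a positive measure on $\{(r,s):r\le s\}$.

**(F4)** (Logarithmic Hardy–Littlewood–Sobolev inequality [CaL, Be].) If $g$ is a bounded probability density on $\mathbb R^d$ with $\int g\log(1+|x|)<\infty$, then
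$$\int g\log g+d\iint\log|x-y|\,g(x)g(y)\,dx\,dy\ge-C_d.$$

## 2. The mean field equation

In Sections 2–5 we fix $n\ge2$, $\beta>0$ and
$$W(x)=\tfrac12\sum_i a_ix_i^2,\qquad a_i\ge0,\qquad m:=\#\{i:a_i=0\}<n.$$
Let $\mathcal D$ be the set of bounded probability densities $\rho$ on $\mathbb R^n$ with $\int\rho\log(1+|x|)<\infty$. Put
$$U_g(x)=-\beta\int\log|x-y|\,g(y)\,dy,\qquad \omega(x)=e^{-W(x)}(1+|x|)^{-\beta}.$$
We study the equation
$$\log\rho=U_\rho-W+\mathrm{const},\qquad\rho\in\mathcal D. \tag{4}$$
A function is called *symmetric* if it is even in each variable.

**Theorem 4.** *Equation (4) has a solution if and only if $2m<\beta<2n$. In that case it has exactly one symmetric solution, and the other solutions are its translates along the subspace $\{W=0\}$.*

Let $\ell(z)=\log(1+1/|z|)$, so that $\ell\in L^{n+1}(\mathbb R^n)$. We have
$$\Big|\log\frac{1+|x|}{|x-y|}\Big|\le\Big|\log\frac{1+|x|}{1+|x-y|}\Big|+\ell(x-y)\le\log(1+|y|)+\ell(x-y). \tag{5}$$
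For $\rho\in\mathcal D$ we have $\ell*\rho\in C_0(\mathbb R^n)$, because $\rho\in L^{1+1/n}$. Dominated convergence then shows that
$$x\mapsto\int\Big|\log\frac{1+|x|}{|x-y|}\Big|\rho(y)\,dy\quad\text{is bounded and tends to $0$ at infinity.} \tag{6}$$
In particular $U_\rho+\beta\log(1+|x|)\in C_0(\mathbb R^n)$.

**Lemma 5.** *Let $\rho$ solve (4). Then $\rho/\omega$ is bounded above and below by positive constants, and $(1+W)^k\log^k(2+|x|)\,\rho\in L^1\cap L^\infty$ for every $k$. Moreover $U_\rho$ is smooth, its derivatives of positive order are bounded, and $|\partial^\alpha\rho|\le C_\alpha(1+W)^{|\alpha|}\rho$.*

*Proof.* The first claim follows from (6). Hence $\omega\in L^1$, that is, $\beta>m$. This gives the second claim.

The kernel in $\nabla U_\rho=-\beta\frac{z}{|z|^2}*\rho$ lies in $L^1+L^\infty$. So if the derivatives of $\rho$ of order at most $k$ lie in $L^1\cap L^\infty$, then those of $U_\rho$ of orders $1,\dots,k+1$ are bounded and continuous. Equation (4) then gives the bound on $\partial^\alpha\rho$ for $|\alpha|=k+1$. The lemma follows by induction. ∎

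**Lemma 6.** *If (4) has a solution, then $2m<\beta<2n$.*

*Proof.* Let $\xi(x)=x_i\chi(x/R)$, where $\chi\in C_c^\infty$ equals $1$ near $0$. Integrating by parts and symmetrizing gives
$$\int\rho\,\partial_i\xi=a_i\int x_i\xi\rho+\frac\beta2\iint\frac{(\xi(x)-\xi(y))(x_i-y_i)}{|x-y|^2}\rho(x)\rho(y).$$
The functions $\xi$ are Lipschitz uniformly in $R$, so we may let $R\to\infty$:
$$1=a_i\int x_i^2\rho+\frac\beta2\iint\frac{(x_i-y_i)^2}{|x-y|^2}\rho(x)\rho(y).$$
Summing over all $i$ gives $n>\beta/2$. Summing over the $m<n$ indices with $a_i=0$ gives $m<\beta/2$. ∎

**Lemma 7.** *After a translation along $\{W=0\}$, every solution of (4) is symmetric and nonincreasing on $\mathbb R^n_+$.*

*Proof.* We use moving planes in integral form (cf. [CLO]), in the variable $x_1$, say. Let $\Sigma_\lambda=\{x_1>\lambda\}$, let $x^\lambda$ be the reflection of $x$ in $\partial\Sigma_\lambda$, and put $w_\lambda(x)=\log\rho(x)-\log\rho(x^\lambda)$ on $\Sigma_\lambda$. Then
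$$w_\lambda(x)=-2a_1\lambda(x_1-\lambda)+\beta\int_{\Sigma_\lambda}G_\lambda(x,y)\big(\rho(y)-\rho(y^\lambda)\big)dy, \tag{7}$$
where
$$0<G_\lambda(x,y):=\log\frac{|x-y^\lambda|}{|x-y|}\le\log\big(1+2(y_1-\lambda)\big)+\ell(x-y).$$

Call $\lambda$ *allowed* if $a_1\lambda\ge0$. For such $\lambda$, $\sup w_\lambda^+$ is finite by (6). Let $E_\lambda=\{w_\lambda>0\}$. Since $\rho(y)-\rho(y^\lambda)\le\rho(y)w_\lambda^+(y)$, equation (7) gives $\sup w_\lambda^+\le\theta_\lambda\sup w_\lambda^+$, with
$$\theta_\lambda=\beta\int_{E_\lambda}\log\big(1+2(y_1-\lambda)\big)\rho\,dy+\beta\|\ell\|_{n+1}\|\rho1_{E_\lambda}\|_{1+1/n}.$$
Thus $w_\lambda\le0$ whenever $\lambda$ is allowed and $\theta_\lambda<1$. This applies to all large $\lambda$.

Let $\lambda_0$ be the infimum of the allowed $\lambda$ such that $w_{\lambda'}\le0$ for all $\lambda'\ge\lambda$. It is finite, since $w_\lambda\le0$ implies $\int_{\Sigma_\lambda}\rho\le\frac12$. By continuity $w_{\lambda_0}\le0$.

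Suppose that $a_1>0$ and $\lambda_0>0$, or that $a_1=0$ and $w_{\lambda_0}\not\equiv0$. Then (7) gives $w_{\lambda_0}<0$ throughout $\Sigma_{\lambda_0}$. Hence $1_{E_\lambda}\to0$ a.e. and $\theta_\lambda\to0$ as $\lambda\to\lambda_0$. This contradicts the definition of $\lambda_0$.

So if $a_1=0$, then $\rho$ is even about $\{x_1=\lambda_0\}$. If $a_1>0$, then $\lambda_0=0$, and evenness follows by arguing from the other side as well. In both cases $\rho$ is nonincreasing in $x_1$ for $x_1>\lambda_0$. ∎

A probability density has at most one centre of symmetry. Hence every symmetric solution is itself nonincreasing on $\mathbb R^n_+$.

## 3. Solutions are associated Gaussian mixtures

In Sections 3 and 4, $\rho$ is any symmetric solution of (4), and $U=U_\rho$. For $s\in\mathbb R^n_+$ let
$$\gamma_s(x)=\kappa(s)\exp\Big(-\sum_i\frac{x_i^2}{2s_i}\Big),\qquad\kappa(s)=\prod_i(2\pi s_i)^{-1/2}.$$
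We identify a scalar $\tau>0$ with $(\tau,\dots,\tau)$ and write $H_\tau g=\gamma_\tau*g$. Thus $H_\tau\gamma_s=\gamma_{s+\tau}$.

In Frullani's formula
$$-\log|z|=\frac12\int_0^\infty\big(e^{-|z|^2/(2\tau)}-e^{-1/(2\tau)}\big)\frac{d\tau}{\tau} \tag{8}$$
the integrand has one sign for each $z$. Fubini's theorem therefore gives
$$U(x)-U(0)=\int_0^\infty\big(H_\tau\rho(x)-H_\tau\rho(0)\big)\,d\mu(\tau),\qquad d\mu:=\frac\beta2(2\pi\tau)^{n/2}\frac{d\tau}\tau. \tag{9}$$

On $\mathbb R^n_+$ we use the variables $t_i=x_i^2/2$ and the operators
$$R^\alpha=x^\alpha(-\partial_t)^\alpha,\qquad\partial_{t_i}=x_i^{-1}\partial_{x_i}.$$
Note that $R^{e_i}=-\partial_{x_i}$.

**Lemma 8.** *Let $f$ be smooth and symmetric, with bounded derivatives of all positive orders.*

*(i) $R^\alpha f$ is bounded for every $\alpha\ne0$.*

*(ii) There are kernels $p^\alpha_\tau(x,y)=p^\alpha_\tau(y,x)>0$ on $\mathbb R^n_+\times\mathbb R^n_+$ such that, if $f$ is also bounded,*
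$$R^\alpha H_\tau f(x)=\int_{\mathbb R^n_+}p_\tau^\alpha(x,y)\,R^\alpha f(y)\,dy. \tag{10}$$
*They satisfy $p^\alpha_\tau<p^{e_i}_\tau$ whenever $\alpha\ge e_i$ and $\alpha\neq e_i$. For $\alpha\in\{0,1\}^n$, $p_\tau^\alpha$ is the kernel of $H_\tau$ on functions with the same parities as $x^\alpha$.*

*Proof.* By treating one variable at a time and taking products of kernels, we may work in one dimension.

(i) For $x\ge1$ use $R^kf=\sum_{j=1}^kc_{kj}x^{j-k}f^{(j)}$. For $x\le1$ iterate the identity $x^{-1}f'(x)=\int_0^1f''(\theta x)d\theta$. In both cases $|R^kf|\le C_k\max_{1\le j\le2k}\|f^{(j)}\|_\infty$.

(ii) Let $b_k(z)=\sqrt z\,I_{k-1/2}(z)$, where $I_{k-1/2}$ is the modified Bessel function. Then $b_k>0$, and $b_k(z)\sim c_kz^k$ as $z\to0$. The Bessel recurrences read
$$b_k'-\frac kzb_k=b_{k+1},\qquad b_{k+1}'+\frac kzb_{k+1}=b_k.$$
They give $\big(e^z(b_k-b_{k+1})\big)'=\frac kze^z(b_k+b_{k+1})\ge0$. Since $b_k>b_{k+1}$ near $0$, this inequality holds for all $z>0$. Put
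$$p^k_\tau(x,y)=\tau^{-1/2}\,b_k(xy/\tau)\,e^{-(x^2+y^2)/(2\tau)}.$$
As $b_0=\sqrt{2/\pi}\cosh$ and $b_1=\sqrt{2/\pi}\sinh$, the kernels $p^0_\tau$ and $p^1_\tau$ are the even and odd heat kernels. In particular (10) holds for $k=0$. The recurrences also give
$$\Big(-\partial_x+\frac kx\Big)p^k_\tau=\Big(\partial_y+\frac ky\Big)p_\tau^{k+1}.$$
Since $R^{k+1}=(-\partial_x+k/x)R^k$, formula (10) follows by induction and integration by parts. The boundary terms vanish because $R^kf$ is bounded and $p^{k+1}_\tau(x,y)\to0$ as $y\to0$ or $y\to\infty$. ∎

By Lemma 5, $|\partial^\alpha H_\tau\rho|\le C_\alpha\min(1,\tau^{-(n+|\alpha|)/2})$. So we may differentiate (9) and obtain
$$R^\alpha U(x)=\int_0^\infty\Big(\int_{\mathbb R^n_+}p^\alpha_\tau(x,y)R^\alpha\rho(y)\,dy\Big)d\mu(\tau),\qquad\alpha\ne0. \tag{11}$$
For measurable $g\ge0$ on $\mathbb R^n_+$ define
$$K_\alpha g(x)=\int_0^\infty\!\!\int_{\mathbb R^n_+}p_\tau^\alpha(x,y)g(y)\rho(y)\,dy\,d\mu(\tau)\in[0,\infty].$$
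By Tonelli's theorem, $K_\alpha$ is symmetric with respect to $\rho\,dx$.

Let $\zeta_i=-\partial_i\log\rho\in L^2(\rho)$. On $\mathbb R^n_+$ it is nonnegative and not identically zero. So (11) gives
$$\zeta_i=a_ix_i+K_{e_i}\zeta_i>0\quad\text{on }\mathbb R^n_+. \tag{12}$$

**Lemma 9.** *Suppose that $|\alpha|\ge2$, or that $\alpha=e_i$ with $a_i>0$. If $g\in L^2(\mathbb R^n_+,\rho)$ and $0\le g\le K_\alpha g$, then $g=0$ a.e.*

*Proof.* Choose $i$ with $\alpha\ge e_i$. By (12) and Lemma 8, $K_\alpha\zeta_i<\zeta_i$ on $\mathbb R^n_+$. On the other hand,
$$\int g\zeta_i\rho\le\int(K_\alpha g)\zeta_i\rho=\int g(K_\alpha\zeta_i)\rho,$$
and the left side is finite. Hence $g=0$. ∎

**Proposition 10.** *There is an associated probability measure $\nu$ on $\mathbb R^n_+$ such that*
$$\rho=\int\gamma_\sigma\,d\nu(\sigma). \tag{13}$$

*Proof.* **Step 1: complete monotonicity.** We show by induction on $|\alpha|\ge1$ that $R^\alpha\log\rho\ge0$ on $\mathbb R^n_+$. For $|\alpha|=1$ this is (12).

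Let $|\alpha|\ge2$ and $g=R^\alpha\log\rho$. Since $W$ is linear in $t$, we have $g=R^\alpha U$, which is bounded by Lemma 8(i). By the chain rule in the variables $t$, the function $\rho^{-1}R^\alpha\rho-g$ is a polynomial with nonnegative coefficients in the functions $R^\delta\log\rho$ with $0<|\delta|<|\alpha|$. The induction hypothesis gives
$$R^\alpha\rho\ge\rho g\ge-\rho g^-.$$
Now (11) yields $g\ge-K_\alpha g^-$, so $g^-\le K_\alpha g^-$. By Lemma 9, $g\ge0$.

It follows that $(-\partial_t)^\alpha\rho\ge0$ for all $\alpha$. By (F1), $\rho(x)=\int e^{-q\cdot t}dM(q)$, where $M$ has mass $\rho(0)$. Integrating in $x$ gives $\int w_0\,dM=1$, where
$$w_\varepsilon(q):=\prod_i\Big(\frac{2\pi}{q_i+\varepsilon}\Big)^{1/2}.$$
In particular $M$ is carried by $\mathbb R^n_+$. Thus (13) holds with $\nu$ the image of $w_0M$ under $\sigma_i=1/q_i$. This map reverses the order, so it remains to prove that $w_0M$ is associated.

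**Step 2: infinite divisibility.** Insert (13) into (9) and use (4). We obtain
$$\frac1{\rho(0)}\int e^{-q\cdot t}dM(q)=\frac{\rho(x)}{\rho(0)}=\exp\Big(-a\cdot t-\int_{\mathbb R^n_+}(1-e^{-q\cdot t})\,d\Lambda(q)\Big). \tag{14}$$
Here $\Lambda$ is the image of $\kappa(\sigma+\tau)\,d\nu(\sigma)\,d\mu(\tau)$ under $q_i=1/(\sigma_i+\tau)$. The last integral in (14) is finite, so $\Lambda$ is finite on compact subsets of $\mathbb R^n_+$.

Restrict $\Lambda$ to $[1/N,N]^n$ and discretize finely. This gives finitely supported measures $\Lambda_N$ for which the right side of (14) converges, for each $t$, to its value for $\Lambda$. Write $\Lambda_N=\sum_{j=1}^J\lambda_j\delta_{q^j}$. For $\Lambda_N$, the right side of (14) is the Laplace transform of the law $M_N$ of
$$q(k)=a+\sum_jk_jq^j,$$
where the $k_j$ are independent Poisson variables with means $\lambda_j$. By the continuity theorem for Laplace transforms, $M_N\to M/\rho(0)$ weakly.

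**Step 3: association.** Fix $\varepsilon>0$. Up to normalization, $w_\varepsilon M_N$ is the image under the nondecreasing map $k\mapsto q(k)$ of the weight
$$p(k)=w_\varepsilon(q(k))\prod_j\frac{\lambda_j^{k_j}}{k_j!}.$$
For real $k\ge0$,
$$\partial_{k_j}\partial_{k_l}\log w_\varepsilon(q(k))=\frac12\sum_i\frac{q^j_i\,q^l_i}{(q_i(k)+\varepsilon)^2}\ge0.$$
Hence $p$ satisfies the lattice condition in (F2). Its normalized restrictions to finite boxes are associated, and therefore so is the normalization of $w_\varepsilon M_N$.

Let $N\to\infty$, using that $w_\varepsilon$ is bounded and continuous on $[0,\infty)^n$. Then let $\varepsilon\downarrow0$, using monotone convergence. By (F2), $w_0M$ is associated. ∎

## 4. Every solution is stable

Let $\langle\cdot,\cdot\rangle$ be the inner product of $L^2(\rho)$. Put $\Pi f=f-\int f\rho$ and $\mathcal H=\Pi L^2(\rho)$, and let $\mathcal H_0\subset\mathcal H$ be the subspace of symmetric functions. The linearization of (4) is $\phi=T\phi$, where
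$$T:\mathcal H\to\mathcal H,\qquad T\phi=\Pi U_{\phi\rho}.$$
By Lemma 5, $\log|x-y|\in L^2(\rho\otimes\rho)$. So $T$ is compact and self-adjoint. By (8) and dominated convergence, $T$ is the Hilbert–Schmidt limit as $\varepsilon\to0$ of the operators
$$T_\varepsilon\phi=\Pi\int_\varepsilon^{1/\varepsilon}H_\tau(\phi\rho)\,d\mu(\tau). \tag{15}$$
Since $H_\tau=H_{\tau/2}^2$, the operator $T$ is positive semidefinite. It preserves parity in each variable.

**Proposition 11.** *The norm of $T$ on $\mathcal H_0$ is strictly less than $1$.*

### The invariant cone

Let $\Gamma=\{(r,s)\in\mathbb R^n_+\times\mathbb R^n_+:r\le s\}$. For $(r,s)\in\Gamma$ put
$$\psi_{r,s}=\gamma_r-\gamma_s,\qquad h_{r,s}(\sigma)=\int\psi_{r,s}\gamma_\sigma\,dx=\kappa(r+\sigma)-\kappa(s+\sigma).$$
Both $\kappa$ and $-\partial_i\kappa=\kappa/(2s_i)$ are nonincreasing. Therefore $h_{r,s}$ is bounded, nonnegative and nonincreasing.

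Let $\mathcal C\subset\mathcal H_0$ be the closed convex cone generated by the functions $\Pi\psi_{r,s}$ with $(r,s)\in\Gamma$.

Call $g\in\mathcal H_0$ a *compression* if there is a finite positive measure $\eta$ on $\Gamma$ such that
$$g\rho=\int_\Gamma\psi_{r,s}\,d\eta(r,s),\qquad\int_\Gamma(\gamma_r+\gamma_s)\,d\eta(r,s)\le C\rho. \tag{16}$$
The second condition serves only to justify Fubini's theorem.

**Lemma 12.** *The functions $\Pi\psi_{r,s}$, for $(r,s)\in\Gamma$, and $\Pi e^{-W}$ are compressions.*

*Proof.* Let $h\ge0$ be bounded, continuous and nonincreasing on $\mathbb R^n_+$, and put $\bar h=\int h\,d\nu$. Since $\nu$ is associated, $\int fh\,d\nu\le\bar h\int f\,d\nu$ for every bounded nondecreasing Borel $f$. By (F3) there is a measure $\eta$ on $\Gamma$ with marginals $h\nu$ and $\bar h\nu$. Hence
$$\int(h(\sigma)-\bar h)\gamma_\sigma\,d\nu(\sigma) \tag{17}$$
has a representation as in (16), with $C=2\sup h$.

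Write $s{:}\sigma$ for the vector with entries $s_i\sigma_i/(s_i+\sigma_i)$. Then
$$\gamma_s\gamma_\sigma=\kappa(s+\sigma)\gamma_{s:\sigma},\qquad r{:}\sigma\le s{:}\sigma\le\sigma\quad\text{for }r\le s.$$
With $h=h_{r,s}$, formula (13) gives
$$\rho\,\Pi\psi_{r,s}=\int\kappa(r+\sigma)\,(\gamma_{r:\sigma}-\gamma_{s:\sigma})\,d\nu+\int h(\sigma)\,(\gamma_{s:\sigma}-\gamma_\sigma)\,d\nu+\int(h-\bar h)\gamma_\sigma\,d\nu.$$
The last term is (17), and the first two are already of the form required in (16). They satisfy the bound in (16) because $h(\sigma)\le\kappa(r+\sigma)\le C_{r,s}\,\kappa(s+\sigma)$ and $\gamma_r,\gamma_s,h$ are bounded.

Similarly $e^{-W}\gamma_\sigma=h(\sigma)\gamma_{\tilde\sigma}$, where now $h(\sigma)=\prod_i(1+a_i\sigma_i)^{-1/2}$ and $\tilde\sigma_i=\sigma_i/(1+a_i\sigma_i)\le\sigma_i$. Therefore
$$\rho\,\Pi e^{-W}=\int h(\sigma)(\gamma_{\tilde\sigma}-\gamma_\sigma)\,d\nu+\int(h-\bar h)\gamma_\sigma\,d\nu,$$
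which again has a representation (16). ∎

**Lemma 13.** $T\mathcal C\subset\mathcal C$.

*Proof.* If $g$ is a compression, then (15) and (16) give
$$T_\varepsilon g=\int_\varepsilon^{1/\varepsilon}\!\!\int_\Gamma\Pi\psi_{r+\tau,s+\tau}\,d\eta(r,s)\,d\mu(\tau). \tag{18}$$
The integrand is bounded in $\mathcal H_0$ and takes values in $\mathcal C$. Hence $T_\varepsilon g\in\mathcal C$, and so $Tg\in\mathcal C$. By Lemma 12 this applies to the generators of $\mathcal C$. ∎

**Lemma 14.**

*(i) The linear span of $\mathcal C$ is dense in $\mathcal H_0$.*

*(ii) If $\phi\in\mathcal C\setminus\{0\}$, then $\langle\phi,\psi_{r,s}\rangle>0$ for all $(r,s)\in\Gamma$ with $r\ne s$.*

*(iii) If $\phi\in\mathcal C$, then $-\langle\phi,W\rangle\ge\langle\phi,e^{-W}\rangle$.*

*Proof.* For $\phi\in\mathcal H_0$ let $F_\phi(s)=\langle\phi,\gamma_s\rangle$. This function is real analytic on $\mathbb R^n_+$, and $|F_\phi(s)|\le\kappa(s)\|\phi\|$. If $F_\phi\equiv0$, then the image of $\phi\rho\,dx$ under $x\mapsto t$ has zero Laplace transform. By symmetry this forces $\phi=0$.

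(i) If $\phi\perp\mathcal C$, then $F_\phi(r)=F_\phi(r+\tau)$ for all $\tau>0$. Letting $\tau\to\infty$ gives $F_\phi\equiv0$.

(ii) For a compression $g$, the function $F_g=\int h_{r,s}\,d\eta$ is nonnegative and nonincreasing. By Lemma 12 the same holds for $F_\phi$ whenever $\phi\in\mathcal C$.

Suppose that $F_\phi(r)=F_\phi(s)$, where $r\le s$ and $r_i<s_i$. Then $\theta\mapsto F_\phi(r+\theta e_i)$ is constant on $[0,s_i-r_i]$. By analyticity it is constant on $[0,\infty)$, and its limit at infinity is $0$. So $F_\phi(r)=0$, and $F_\phi$ vanishes on the open set $r+\mathbb R^n_+$. Hence $F_\phi\equiv0$ and $\phi=0$.

(iii) The function $f=W+e^{-W}\in L^2(\rho)$ is convex, because $w+e^{-w}$ is convex and nondecreasing for $w\ge0$. If $r\le s$, then $\gamma_s$ is the convolution of $\gamma_r$ with a centred Gaussian measure. Jensen's inequality gives $\int f\psi_{r,s}\,dx\le0$. Thus $\langle g,f\rangle\le0$ for every compression $g$, and hence for every $g\in\mathcal C$. ∎

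### Dilations

**Lemma 15.** *The function $Z=n+x\cdot\nabla\log\rho$ lies in $\mathcal H_0$. It satisfies $Z-TZ=-2\,\Pi W$, and $\langle\phi,Z\rangle\ge0$ for all $\phi\in\mathcal C$.*

*Proof.* By (13), $x_i\partial_i\rho=-\int(x_i^2/\sigma_i)\gamma_\sigma\,d\nu$ a.e. Hence $\int x_i\partial_i\rho=-1$. By the Cauchy–Schwarz inequality,
$$\int\frac{(x_i\partial_i\rho)^2}{\rho}\,dx\le\iint\frac{x_i^4}{\sigma_i^2}\gamma_\sigma\,dx\,d\nu=3.$$
So $Z\in\mathcal H_0$.

We have $Z\rho=\operatorname{div}(x\rho)$. Integration by parts, justified by the logarithmic moment of $\rho$, gives
$$U_{Z\rho}(x)=\beta\int\frac{(y-x)\cdot y}{|x-y|^2}\rho(y)\,dy=\beta+x\cdot\nabla U(x).$$
Since $Z=n-2W+x\cdot\nabla U$, the identity $Z-TZ=-2\,\Pi W$ follows.

Finally, because $h_{r,s}$ is nonincreasing,
$$\langle\Pi\psi_{r,s},Z\rangle=-\int\rho\,x\cdot\nabla\psi_{r,s}=\frac{d}{d\theta}\Big|_{\theta=1}\int\psi_{r,s}(x/\theta)\rho(x)\,dx=\frac d{d\theta}\Big|_{\theta=1}\int h_{r,s}(\sigma/\theta^2)\,d\nu\ge0.$$
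This proves the last claim. ∎

**Proof of Proposition 11.** Let $\lambda$ be the norm of $T$ on $\mathcal H_0$. We may assume $\lambda>0$, so that $\lambda$ is the top eigenvalue.

By Lemma 14(i), some $\phi_0\in\mathcal C$ has a nonzero projection $\phi$ onto the top eigenspace. Since $T$ is positive semidefinite, $\lambda^{-k}T^k\phi_0\to\phi$. By Lemma 13, $\phi\in\mathcal C$.

The function $g=\Pi e^{-W}$ is a nonzero compression, so its measure $\eta$ gives positive mass to $\{r\ne s\}$. By (18) and Lemma 14(ii),
$$\lambda\langle\phi,e^{-W}\rangle=\langle\phi,Tg\rangle=\int_0^\infty\!\!\int_\Gamma\langle\phi,\psi_{r+\tau,s+\tau}\rangle\,d\eta\,d\mu>0.$$
Lemmas 15 and 14(iii) now give
$$(1-\lambda)\langle\phi,Z\rangle=\langle\phi,Z-TZ\rangle=-2\langle\phi,W\rangle\ge2\langle\phi,e^{-W}\rangle>0.$$
Since $\langle\phi,Z\rangle\ge0$, we conclude that $\lambda<1$. ∎

**Proposition 16.** *The kernel of $1-T$ on $\mathcal H$ is spanned by the functions $\zeta_i$ with $a_i=0$.*

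*Proof.* If $a_i=0$, then $\zeta_i=-\partial_iU=U_{\zeta_i\rho}$, so $T\zeta_i=\zeta_i$.

Conversely, let $T\phi=\phi$. We may assume that $\phi$ has the parities of $x^\alpha$ for some $\alpha\in\{0,1\}^n$. If $\alpha=0$, then $\phi=0$ by Proposition 11.

If $\alpha\ne0$, then (15) and Lemma 8 give $\pm T_\varepsilon\phi\le K_\alpha\phi^\pm$ on $\mathbb R^n_+$. Hence $\phi^\pm\le K_\alpha\phi^\pm$. By Lemma 9, $\phi=0$ unless $\alpha=e_i$ with $a_i=0$.

In that remaining case, subtract a multiple of $\zeta_i$ so that $\phi\perp\zeta_i$. Pairing $\phi^+\le K_{e_i}\phi^+$ with $\zeta_i=K_{e_i}\zeta_i>0$ shows that $\phi^+=K_{e_i}\phi^+$ a.e. The kernel is positive, so on $\mathbb R^n_+$ either $\phi>0$ a.e. or $\phi\le0$ a.e. Orthogonality to $\zeta_i$ forces $\phi=0$. ∎

## 5. Existence and uniqueness

Assume $2m<\beta<2n$. For $f\in C_0=C_0(\mathbb R^n)$ define
$$\rho_f=\frac{\omega e^f}{\int\omega e^f}\in\mathcal D,\qquad\Phi(f)=U_{\rho_f}+\beta\log(1+|x|).$$
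By (6), $f\mapsto\rho_f$ is a bijection from the fixed points of $\Phi$ in $C_0$ onto the solutions of (4).

We can write $\Phi(f)=\mathcal L\big(e^f/\int\omega e^f\big)$, where
$$\mathcal Lg(x)=\beta\int\log\frac{1+|x|}{|x-y|}\,g(y)\omega(y)\,dy.$$
The functions $\mathcal Lg$ with $\|g\|_\infty\le1$ are uniformly Lipschitz. By (6) they are uniformly bounded and tend to $0$ uniformly at infinity. Hence $\mathcal L:L^\infty\to C_0$ is compact. It follows that $\Phi:C_0\to C_0$ is smooth, maps bounded sets to precompact sets, and has compact derivatives.

For $\rho\in\mathcal D$ with $\int W\rho<\infty$, define the free energy
$$\mathcal E(\rho)=\int\rho\log\rho+\int W\rho+\frac\beta2\,\mathcal I(\rho),\qquad\mathcal I(g)=\iint\log|x-y|\,g(x)g(y).$$
All terms are finite, and $f\mapsto\mathcal E(\rho_f)$ is continuous on $C_0$.

Let $\hat\rho$ be the probability density proportional to $e^{U_\rho-W}$. If $\rho=\rho_f$, then $\hat\rho=\rho_{\Phi(f)}$. Expanding $\mathcal I$ about $\rho$ gives
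$$\mathcal E(\rho)-\mathcal E(\hat\rho)=\int\rho\log\frac\rho{\hat\rho}-\frac\beta2\,\mathcal I(\hat\rho-\rho)\ge\int\rho\log\frac\rho{\hat\rho}\ge0. \tag{19}$$
Here $\mathcal I(\hat\rho-\rho)\le0$ by (8), since $\hat\rho-\rho$ has integral zero and Gaussian kernels are positive definite. In particular $\mathcal E(\hat\rho)=\mathcal E(\rho)$ only if $\hat\rho=\rho$.

**Lemma 17.** *Let $f_0\in C_0$, $f_k=\Phi^k(f_0)$ and $\rho_k=\rho_{f_k}$. Suppose that*
$$\sup_k\int\big(\log^+\rho_k+\log(1+|x|)\big)\rho_k<\infty. \tag{20}$$
*Then a subsequence of $(f_k)$ converges to a fixed point $f_*$ of $\Phi$, and $\mathcal E(\rho_{f_*})\le\mathcal E(\rho_0)$.*

*Proof.* For $|x-y|\ge1$ we have $\ell(x-y)\le\log2$. For $|x-y|<1$, Young's inequality gives
$$\rho_k(y)\ell(x-y)\le\rho_k(y)\log^+\rho_k(y)+e^{\ell(x-y)},$$
and $e^{\ell(z)}=1+1/|z|$ is locally integrable. So (5) and (20) show that $(f_k)$ is bounded. As $f_{k+1}=\Phi(f_k)$, the sequence is precompact.

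Let $f_*$ be a limit point. The sequence $\mathcal E(\rho_k)$ is nonincreasing, so it converges to both $\mathcal E(\rho_{f_*})$ and $\mathcal E(\rho_{\Phi(f_*)})$. By (19), $\Phi(f_*)-f_*$ is constant. It lies in $C_0$, so it is zero. ∎

Write $\log=\log^+-\log^-$, and put
$$S_\pm=\int\rho\log^\pm\rho,\qquad\mathcal I_\pm=\iint\log^\pm|x-y|\,\rho(x)\rho(y).$$

**Lemma 18.** *For $\rho\in\mathcal D$, with $C$ independent of $\rho$,*
$$n\,\mathcal I_-\le S_++C,\qquad S_-\le\int W\rho+m\,\mathcal I_++C.$$

*Proof.* For the first inequality, Riesz's rearrangement inequality lets us assume that $\rho$ is radially nonincreasing. Let $D$ be the ball of radius $\frac12$ about $0$. Outside $D$ we have $\rho\le1/|D|$. So the pairs $(x,y)\notin D\times D$ contribute at most $C$ to $\mathcal I_-$. Let $\theta=\int_D\rho\in(0,1]$. Applying (F4) to $\rho1_D/\theta$ gives
$$n\iint_{D\times D}\log^-|x-y|\,\rho(x)\rho(y)\le\theta\int_D\rho\log\rho-\theta^2\log\theta+C\le S_++C.$$

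For the second inequality, note that for any function $0\le g\le1$,
$$\rho\log^-\rho\le\rho\log(1/g)+g. \tag{21}$$
If $m=0$, take $g=e^{-W}$. Otherwise let $x''\in\mathbb R^m$ collect the coordinates with $a_i=0$. Let $\tilde g\le1$ be the density obtained by averaging the $x''$-marginal of $\rho$ over each unit lattice cube. Take $g=e^{-W}\tilde g(x'')$, whose integral does not depend on $\rho$. By (21) and (F4) in $\mathbb R^m$,
$$S_-\le\int W\rho-\int\tilde g\log\tilde g+C\le\int W\rho+m\,\mathcal I(\tilde g)+C.$$
Finally, $\mathcal I(\tilde g)\le\iint\log(|x-y|+2\sqrt m)\rho(x)\rho(y)\le\mathcal I_++C$. ∎

**Proof of Theorem 4.** Let $X\subset C_0$ be the closed subspace of symmetric functions. It is invariant under $\Phi$. By Lemmas 6 and 7, it suffices to show that $\Phi$ has exactly one fixed point in $X$ when $2m<\beta<2n$.

*Every fixed point in $X$ is attracting.* Let $f\in X$ be fixed, and put $\rho=\rho_f$. Then $\Phi'(f)\psi=U_{\rho\,\Pi\psi}$. Suppose $\Phi'(f)\psi=\lambda\psi$ with $\psi\ne0$ in the complexification of $X$. Then $\Pi\psi\ne0$ and $T\Pi\psi=\lambda\Pi\psi$, so $|\lambda|<1$ by Proposition 11.

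Since $\Phi'(f)$ is compact, its spectral radius on $X$ is less than $1$. Hence some iterate of $\Phi$ is a contraction near $f$, and every orbit starting near $f$ in $X$ converges to $f$.

*Every orbit in $X$ converges.* By Lemma 18,
$$\mathcal E(\rho)=S_+-S_-+\int W\rho+\frac\beta2(\mathcal I_+-\mathcal I_-)\ge\Big(1-\frac\beta{2n}\Big)S_++\Big(\frac\beta2-m\Big)\mathcal I_+-C.$$
Both coefficients are positive. For symmetric $\rho$ we also have $\mathcal I_+\ge\frac12\int\rho\log^+|x|$, because $\max(|x-y|,|x+y|)\ge|x|$.

The energy does not increase along an orbit, so (20) holds. By Lemma 17 the orbit accumulates at a fixed point. That point is attracting, so the orbit converges to it.

*Conclusion.* The basins of attraction of the fixed points are open, nonempty and pairwise disjoint, and they cover $X$. Since $X$ is connected, there is exactly one fixed point. ∎

## 6. Proofs of the geometric results

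We use two standard facts. The function $\frac{2}{(n-1)!\,|S^n|}\log\frac1{|x|}$ is a fundamental solution of $(-\Delta)^{n/2}$, and this operator annihilates polynomials of degree at most $n-1$. For odd $n$, see [H1, §2]. Throughout this section
$$\beta=\frac{2nV}{|S^n|},\qquad\rho=\frac{e^{nu}}V .$$

**Proof of Theorem 1.** Let $u$ be a non-spherical solution, with $u=o(|x|^4)$ if $n\ge5$. By Theorem A, $P$ is nonconstant, bounded below, and of degree at most $3$. Therefore $P=(x-\bar x)\cdot B(x-\bar x)+\mathrm{const}$ with $B\ge0$ and $B\ne0$. After a rigid motion, $nP=W+\mathrm{const}$, where the $a_i$ are the eigenvalues of $2nB$ and $m=\dim\ker B$.

Since $|x-y|\le(1+|x|)(1+|y|)$, the integral formula in (2) gives $\rho\ge c\,\omega$ for some $c>0$. Hence $\beta>m$. The asymptotics in (2) give $\rho\le Ce^{-W}(1+|x|)^{-\beta'}$ for any $\beta'\in(m,\beta)$. So $\rho\in\mathcal D$, and $\rho$ solves (4).

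Conversely, let $\rho$ solve (4). By Lemma 5 and the two facts above, $u=\frac1n\log(V\rho)$ is a smooth solution of (1) with volume $V$. By (6) it has the expansion stated in (a).

The condition $2m<\beta<2n$ is exactly (3). So Theorem 4 shows that solutions with data $(B,V)$ exist precisely for admissible pairs, and that they are all translates of one even solution. The function $u$ determines $B$ and $V$, and $e^{nu}$ has at most one centre of symmetry. This proves (a) and (b).

For (c), let $\phi$ be a bounded solution of the linearized equation. The function $\phi-U_{\phi\rho}$ grows at most logarithmically and is annihilated by $(-\Delta)^{n/2}$. Its Fourier transform is thus supported at $0$. So it is a polynomial, and hence a constant. By (6),
$$U_{\phi\rho}=-\beta\Big(\int\phi\rho\Big)\log(1+|x|)+o(1).$$
Boundedness of $\phi$ forces $\int\phi\rho=0$. Thus $\phi\in\mathcal H$ and $T\phi=\phi$. By Proposition 16, $\phi=e\cdot\nabla u$ for some $e\in\ker B$.

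Conversely, if $a_i=0$, then $\zeta_i=-\partial_iU=U_{\zeta_i\rho}$ is bounded and solves the linearized equation. ∎

**Proof of Corollary 2.** An isometry between two such metrics is a conformal diffeomorphism of $\mathbb R^n$, hence a similarity $x\mapsto\lambda O(x-x_0)$. By Theorem 1(a),
$$u_{B,V}(\lambda Ox)+\log\lambda=u_{\lambda^2O^TBO,\,V}(x).$$
By Theorem 1(b), the similarity therefore pulls the metric of $u_{B,V}$ back to that of $u_{B',V'}$ if and only if $x_0=0$, $V'=V$ and $B'=\lambda^2O^TBO$. Both claims follow. ∎

**Proof of Theorem 3.** Now $2(n-1)<\beta<2n$. Take $W=L(|x|^2-1)^2$ with $L=nb\ge1$. Lemma 5, the construction of $\Phi$, inequality (19) and Lemma 17 hold for this $W$ with the same proofs. Since $\deg W=4\le n-1$, each solution of (4) gives a solution of (1) with the required $P$ and $V$.

The first inequality of Lemma 18, and (21) with $g=e^{-W/2}$, give
$$\mathcal E(\rho)\ge\Big(1-\frac\beta{2n}\Big)S_++\frac12\int W\rho-C.$$
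So (20) holds for every $f_0\in C_0$. Starting from $f_0=0$, Lemma 17 produces a radial solution.

Next we bound the energy of any radial density $\rho$. Since $\log|\cdot|$ is subharmonic, $\int\log|x-y|\rho(y)dy\ge\log|x|$. Jensen's inequality then gives
$$\mathcal E(\rho)\ge\int\rho\Big(\log\rho+W+\frac\beta2\log|x|\Big)\ge-\log\int e^{-W}|x|^{-\beta/2}dx\ge\frac12\log L-C,$$
with $C$ independent of $L$. The last step uses $W\ge L(|x|-1)^2$ and $\beta/2<n$.

On the other hand, fix a probability density $\chi\in C_c^\infty$ and let $\rho^L(x)=L^{n/2}\chi(\sqrt L\,(x-e_1))$. By scaling,
$$\mathcal E(\rho^L)\le\frac12\Big(n-\frac\beta2\Big)\log L+C.$$
Since $n-\beta/2<1$, for large $L$ this is less than the energy of every radial density. Start the iteration at $f_0=U_{\rho^L}+\beta\log(1+|x|)$. By (19) and Lemma 17 we obtain a solution with energy at most $\mathcal E(\rho^L)$. It cannot be radial.

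An isometry between the two metrics would be a similarity preserving $P$ up to a constant. It would preserve the unit sphere, where $P$ is minimal, and so it would be orthogonal. This is impossible, since only one of the two solutions is radial. ∎
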